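\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cS{\mathcal{S}}
\def\eps{\varepsilon}
\def\ph{\varphi}
\def\wh{\widehat}
\def\wt{\widetilde}
\def\sgn{\operatorname{sgn}}
\def\Si{\operatorname{Si}}

\begin{document}

\title{Central Limit Theorem for Lattice Bose Gases\\ in the Thermodynamic Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study ergodic ground states of quantum lattice systems in dimension $d\geq 2$, in infinite volume and at fixed coupling. We prove that the long-wavelength fluctuations of every local observable with bounded susceptibility converge to a scale invariant Gaussian field. No gap, decay of correlations or small parameter is assumed. The result applies to the current of any lattice Bose gas with bounded occupation numbers, and to the density and the phase of a hard-core Bose-Einstein condensate.
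\end{abstract}

\section{Introduction}

We consider bosons on the infinite lattice $\bZ^d$, $d \geq 2$, with at most $n_{\max}<\infty$ particles on each site. The formal Hamilton operator is
\begin{equation}\label{eq:H}
H = -\sum_{|x-y|=1} a_x^* a_y + \sum_x W_x .
\end{equation}
Here $W_x$ is the translate by $x$ of an arbitrary real function of finitely many occupation numbers $n_y = a_y^* a_y$. It includes the chemical potential.

For a gas in the Gross-Pitaevskii regime, Rademacher and Schlein \cite{RS} proved that one-particle observables have Gaussian fluctuations in the ground state; see \cite{BKS,BSS} for earlier results on mean-field dynamics. Their proof rests on the norm approximation of \cite{BBCS}, which requires the gas to become infinitely dilute as the number of particles grows. In the thermodynamic limit there is no such approximation. The theory of Landau and Feynman \cite{Fe} predicts that fluctuations are nevertheless Gaussian at long wavelengths, even for strong interactions, because they are carried by sound waves.

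Quantum central limit theorems for mixing states \cite{GV} do not reach this regime. They require summable correlations, and they concern fluctuations of size $\ell^{d/2}$ in a region of diameter $\ell$. In a superfluid, correlations decay slowly and density fluctuations have size $\ell^{(d-1)/2}$. Michoel and Verbeure constructed Gaussian Goldstone modes for solvable Bose gases \cite{MV1} and, under a clustering hypothesis, for general systems \cite{MV2}. Condensation itself is known for hard-core bosons at half filling \cite{DLS,KLS,KK}, and a proof for dilute hard spheres has recently been announced \cite{OA}. These results on condensation do not determine the law of the fluctuations.

We show that Gaussian fluctuations follow from locality and a stability bound alone. The special form of (\ref{eq:H}) plays no role. Consider any quantum lattice system on $\bZ^d$ with finite dimensional site spaces and a translation invariant interaction of finite range. Let $\langle\cdot\rangle$ be a translation invariant ground state, with GNS vector $\Omega$ (see \cite{BR}). From now on $H\geq0$ denotes the GNS Hamiltonian, with $H\Omega=0$, and $P$ denotes the momentum, with spectrum in $[-\pi,\pi]^d$. We write
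\[
B(t,x)=e^{i(tH-x\cdot P)}Be^{-i(tH-x\cdot P)} .
\]
The state is \emph{ergodic} if all translation invariant vectors are multiples of $\Omega$. By the Lieb-Robinson bound \cite{LR,BR}, there are $v,\gamma>0$ such that
\begin{equation}\label{eq:LR}
\|[B(t,x),B']\|\leq C_{B,B'}\, e^{-\gamma(|x|-v|t|)}
\end{equation}
for all local observables $B,B'$.

We say that a self-adjoint local observable $B$ has \emph{bounded susceptibility} if there is a constant $C_0$ such that
\begin{equation}\label{eq:E}
\sum_x f(x)B(0,x)\leq H+C_0\sum_x f(x)^2
\end{equation}
for all finitely supported real $f$. Thus a field coupled to $B$ lowers the energy at most quadratically. For the centred density, (\ref{eq:E}) expresses finite compressibility. For the current of (\ref{eq:H}) it follows from the diamagnetic inequality. Note that (\ref{eq:E}) implies $\langle B\rangle=0$.

For $F$ in the Schwartz space $\cS(\bR^{1+d})$ we define the fluctuation field
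\[
B^\ell(F)=\ell^{-(d+1)/2}\int dt\sum_{x\in\bZ^d}F(t/\ell,x/\ell)\,B(t,x).
\]
We use the notation $z=(t,x)$, $p=(\omega,k)$, $p\cdot z=\omega t-k\cdot x$ and $\wh F(p)=\int F(z)e^{ip\cdot z}dz$.

\begin{theorem}\label{thm:main}
Let $d\geq2$ and let $\langle\cdot\rangle$ be an ergodic ground state. Let $(B_a)$ be a finite family of local observables with bounded susceptibility. Then there is a tempered measure $\Sigma=(\Sigma_{ab})$ on $\bR^{1+d}$, with values in the non-negative matrices, such that
\begin{equation}\label{eq:wick}
\lim_{\ell\to\infty}\big\langle B^\ell_{a_1}(F_1)\cdots B^\ell_{a_n}(F_n)\big\rangle
=\sum_{\pi}\prod_{\{i<j\}\in\pi}\int\wh F_i(-p)\wh F_j(p)\,\Sigma_{a_ia_j}(dp)
\end{equation}
for all $n$ and all $F_1,\dots,F_n\in\cS(\bR^{1+d})$. The sum runs over the pairings $\pi$ of $\{1,\dots,n\}$. The measure $\Sigma$ is concentrated on $\{0<\omega\leq v|k|\}$, and $\Sigma(\lambda\,\cdot)=\lambda^{d+1}\Sigma$ for all $\lambda>0$.
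\end{theorem}

We return to the Bose gas. A \emph{limit state} is a weak limit point, as $L\to\infty$, of the normalized ground state projections of (\ref{eq:H}) on the tori $(\bZ/2L\bZ)^d$. It decomposes into ergodic ground states. In one such component write $\langle a_0\rangle=\sqrt{\rho_0}\,e^{i\phi_0}$, so that $\rho_0$ is the condensate density. Fluctuations of the phase are measured by $\vartheta_x=\operatorname{Im}(e^{-i\phi_0}a_x)$. For real $f$ with $\wh f\in C_c^\infty(\bR^d\setminus\{0\})$, set
\[
\begin{split}
\cN^\ell(f,t)&=\ell^{-(d-1)/2}\sum_x f(x/\ell)\big(n_0(\ell t,x)-\langle n_0\rangle\big),\\
\Theta^\ell(f,t)&=\ell^{-(d+1)/2}\sum_x f(x/\ell)\,\vartheta_0(\ell t,x).
\end{split}
\]
We say that self-adjoint operators $Z_1^\ell,\dots,Z_n^\ell$ satisfy the central limit theorem if the limits $s_{ij}=\lim_{\ell\to\infty}\langle Z_i^\ell Z_j^\ell\rangle$ exist and
\begin{equation}\label{eq:clt}
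\lim_{\ell\to\infty}\big\langle e^{iZ_1^\ell}\cdots e^{iZ_n^\ell}\big\rangle=\exp\Big(-\frac12\sum_j s_{jj}-\sum_{i<j}s_{ij}\Big).
\end{equation}

\begin{corollary}\label{cor:bose}
Let $d\geq2$. The following holds for almost every ergodic component of a limit state of (\ref{eq:H}).
\begin{itemize}
\item[(i)] For every interaction $W$, Theorem \ref{thm:main} applies to the currents $j_m=i(a_0^*a_{e_m}-a_{e_m}^*a_0)$, $m=1,\dots,d$. Real linear combinations of the increments $\cN^\ell(f,t)-\cN^\ell(f,0)$ satisfy the central limit theorem.
\item[(ii)] Let $n_{\max}=1$ and $W_x=\Delta\sum_{y:|y-x|=1}(n_x-\frac12)(n_y-\frac12)$ with $\Delta>0$. Then real linear combinations of the operators $\cN^\ell(f,t)$ and $\Theta^\ell(g,t')$ satisfy the central limit theorem. If $\rho_0>0$, then
\begin{equation}\label{eq:var}
\lim_{\ell\to\infty}\langle\cN^\ell(f,t)^2\rangle\asymp\int|k|\,|\wh f(k)|^2dk,\qquad
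\lim_{\ell\to\infty}\langle\Theta^\ell(f,t)^2\rangle\asymp\int\frac{|\wh f(k)|^2}{|k|}dk ,
\end{equation}
where $\asymp$ denotes upper and lower bounds with positive constants independent of $f$.
\end{itemize}
\end{corollary}

The corollary is proved in Appendix \ref{app}.

\medskip

{\it Remark:} By \cite{KLS,KK}, the model in (ii) condenses in every dimension $d\geq2$ if $\Delta$ is not too large. Components with $\rho_0>0$ then have positive weight, and we obtain a non-degenerate central limit theorem for a strongly interacting condensate. The powers of $|k|$ in (\ref{eq:var}) are those of the covariance in \cite{RS} at small momenta.

{\it Remark:} The proof uses only ergodicity, the positivity of $H$, (\ref{eq:LR}) and (\ref{eq:E}). It therefore also covers even observables of lattice fermions. It does not cover the continuum gas of \cite{RS} or unbounded occupation numbers, where (\ref{eq:LR}) is not available.

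{\it Remark:} By scale invariance, the limit is a superposition of modes with linear dispersion. We do not prove that a superfluid has only one such mode, and we do not compute the speed of sound. The measure $\Sigma$ may vanish, as it does in a gapped state.

{\it Remark:} The proof has two parts. In Section \ref{sec:approx}, a sum rule shows that limit fields create no excitations with $\omega>v|k|$ from the vacuum. This is a lattice and operator version of the dispersion relations along lines $k=\omega\eta$ used in \cite{CJS}. For a different approach to two-point functions on this scale, see \cite{Do}. In Section \ref{sec:proof} we deduce that commutators of limit fields are multiples of the identity. For relativistic fields, conclusions of this kind are due to Jost and Schroer (see \cite{SW}), Pohlmeyer \cite{Po} and Greenberg \cite{Gr}. We have neither Lorentz invariance nor a wave equation. We show instead that certain three-point functions are supported on collinear configurations, a geometry also found for Fermi liquids in \cite{TK}. We then remove them by decomposing into thin tubes. The combination of energy bounds with a fine partition of unity is inspired by \cite{Ba}.

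\section{Approximation of the fluctuation fields}\label{sec:approx}

We choose the unit of time so that $v=1$. Condition (\ref{eq:E}) is preserved, with another constant, by this rescaling and by real linear combinations. Below, $B$ stands for any real linear combination of the $B_a$, and different factors of a product may involve different combinations. For $r\geq1$ let
\[
\|f\|_r^2=r^{-d}\sum_x|f(x/r)|^2,\qquad \|F\|_{n,r}=\sum_{j=0}^n\int\|\partial_t^jF(t,\cdot)\|_r\,dt .
\]
These quantities are bounded by Schwartz norms, uniformly in $r$. Their limits as $r\to\infty$ are denoted by $\|f\|_{L^2}$ and $\|F\|_n$. It will be important that they contain no spatial derivatives.

\begin{lemma}\label{lm:energy}
If the Fourier transform of $F$ in time is supported in $[-\Lambda,\Lambda]$, then
\begin{equation}\label{eq:band}
\|B^r(F)\,{\bf 1}(rH\leq E)\|\leq C(E+\Lambda)^{1/2}\|F\|_{0,r}.
\end{equation}
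For general $F_1,\dots,F_n\in\cS$,
\begin{equation}\label{eq:prod}
\|B^r(F_1)\cdots B^r(F_n)\phi\|\leq C_n\|(1+rH)^n\phi\|\prod_j\|F_j\|_{n,r}.
\end{equation}
\end{lemma}

\begin{proof}
Put $h=rH$ and $b(f)=r^{-(d-1)/2}\sum_xf(x/r)B(0,x)$, so that $B^r(F)=\int e^{ith}b(F(t,\cdot))e^{-ith}dt$. We apply (\ref{eq:E}) to multiples of the real and imaginary parts of $f(\cdot/r)$ and optimize. This gives
\begin{equation}\label{eq:form}
|\langle\phi,b(f)\phi\rangle|\leq C\|f\|_r\|\phi\|\,\|h^{1/2}\phi\| .
\end{equation}
In (\ref{eq:band}), $B^r(F)$ changes $h$ by at most $\Lambda$, so the bound follows from (\ref{eq:form}). For (\ref{eq:prod}), decompose each $F_j$ dyadically in the frequency $\omega$, and $\phi$ dyadically in $h$. The piece of $F_j$ with $1+|\omega|\sim2^{m_j}$ has norm $\|\cdot\|_{0,r}$ at most $C2^{-nm_j}\|F_j\|_{n,r}$. The piece of $\phi$ with $1+h\sim2^{m_0}$ has norm at most $C2^{-nm_0}\|(1+h)^n\phi\|$. Using (\ref{eq:band}) $n$ times costs at most $C\prod_{j=0}^n2^{nm_j/2}$, so the pieces can be summed.
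\end{proof}

By (\ref{eq:prod}) and the kernel theorem, the moments of the fields $B_a^\ell$ are bounded in $\cS'$. Every sequence $\ell\to\infty$ thus has a subsequence along which all moments converge. We fix such a subsequence. The reconstruction theorem \cite{SW} provides a Hilbert space with symmetric fields $\Pi_a(z)$ that have the limiting moments. The fields are defined on the dense invariant domain $\cD$ spanned by their products, smeared with Schwartz kernels and applied to the vacuum. We again write $\Omega$, $H$, $P$ for the vacuum and the generators of translations, which now form the group $\bR^{1+d}$.

We have $H\geq0$. By (\ref{eq:LR}) the fields are local:
\begin{equation}\label{eq:loc}
[\Pi_a(z),\Pi_b(z')]=0\qquad\text{for }|x-x'|>|t-t'|.
\end{equation}
With $F_\lambda=\lambda^{-(d+1)/2}F(\cdot/\lambda)$ we have $B^\ell(F_\lambda)=B^{\lambda\ell}(F)$. Hence (\ref{eq:prod}) gives
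\begin{equation}\label{eq:L2}
\|\Pi(F_{1,\lambda})\cdots\Pi(F_{n,\lambda})\phi\|\leq C_n\|(1+\lambda H)^n\phi\|\prod_j\|F_j\|_n
\qquad(\lambda>0,\ \phi\in\cD).
\end{equation}

Define $\Sigma$ by $\langle\Pi_a(F)\Pi_b(G)\rangle=\int\wh F(-p)\wh G(p)\Sigma_{ab}(dp)$. Inserting $\Omega+\eps\phi$ in (\ref{eq:form}) and letting $\eps\to0$, we find $|\langle\phi,b(f)\Omega\rangle|\leq C\|f\|_r\|h^{1/2}\phi\|$. In the limit this yields
\[
\int(\omega+\delta)^{-1}|\wh u(\omega)|^2|\wh f(k)|^2\,\Sigma_{aa}(dp)\leq C\|u\|_{L^1}^2\|f\|_{L^2}^2
\]
for all $\delta>0$. We let $u$ tend to the Dirac measure and $\delta\to0$. It follows that
\begin{equation}\label{eq:nu}
\sum_a\Sigma_{aa}(dp)=\omega\,\nu_k(d\omega)\,dk ,
\end{equation}
where the $\nu_k$ are measures on $(0,\infty)$ of uniformly bounded mass. In particular, $\Pi(F)\Omega$ is orthogonal to $\ker H$.

The next lemma is the sum rule. It is the only place where we use ergodicity. We write $\Si(s)=\int_0^s u^{-1}\sin u\,du$.

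\begin{lemma}\label{lm:sum}
Let $\wh\ph\in C_c^\infty(\{1<\omega<2,\ |k|<\omega/4\})$ be such that $\kappa=(2\pi)^{-d-1}|\wh\ph|^2$ has integral one. Then $\Pi(\ph_\lambda)\Omega=0$ for all $\lambda>0$. Moreover, there are $\Psi_1\in\cS$ and $y\in\bR$, independent of the subsequence, such that
\begin{equation}\label{eq:Psi1}
\Psi_1(t,x)-\Psi_1(t,0)=\int\kappa(p)\big[\Si(\omega t)-\Si(\omega t-k\cdot x)\big]dp\qquad\text{for }|x|\leq4|t|
\end{equation}
and, whenever $\wh G\in C_c^\infty$,
\begin{equation}\label{eq:sum}
\lim_{\lambda\to0}\int G(z)\Psi_1(w/\lambda)\,i[\Pi(z+w),\Pi(z)]\Omega\;dw\,dz=y\,\wh G(0)\,\Omega .
\end{equation}
\end{lemma}

\begin{proof}
We work on the lattice, with $r$ large. Let $X_r(K)$, for $K\in\cS(\bR^{2d+2})$, be the linear extension of $X_r(F\otimes G)=i[B^r(F),B^r(G)]$. For bounded, rapidly decaying $\Psi$ let
\[
\cC_r(\Psi)=\int dt\sum_x\Psi(t/r,x/r)\,i[B(t,x),B].
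\]
Let $Q={\bf 1}(H\leq\delta,|P|\leq\delta)$, where $\delta r\leq1$. By (\ref{eq:prod}), $\|QX_r(K)Q\|$ is bounded by a Schwartz norm of $K$.

Suppose that $\wh g\in C_c^\infty$. By Poisson summation, averaging the translates of an operator $QYQ$ with weight $r^{-d-1}g(z/r)$ multiplies it by $\wh g(rp)$, where $p$ is the transfer of energy and momentum. If $\wh g=1$ for $|\omega|,|k|\leq2$, we conclude that
\begin{equation}\label{eq:av}
Q\,\cC_r(\Psi)\,Q=QX_r(K_\Psi)Q,\qquad K_\Psi(z+w,z)=\Psi(w)g(z),
\end{equation}
for all $\Psi\in\cS$.

Now let $A_r=B^r(\overline\ph)$. Then $[A_r,A_r^*]=X_r(K)$ with $K=\frac1{2i}(\overline\ph\otimes\ph-\ph\otimes\overline\ph)$, and
\[
\Psi(w):=\int K(z+w,z)\,dz=\int\kappa(p)\sin(p\cdot w)\,dp .
\]
The Fourier transform of $(K-K_\Psi)(z+w,z)$ in $z$ has compact support and vanishes at the origin. This function is therefore a sum of $z$-derivatives of Schwartz functions with compactly supported Fourier transforms in $z$. Between two projections $Q$, such derivatives become commutators with $rH$ or $rP$, and are of order $\delta r$. Also $A_rQ=0$, because $A_r$ lowers the energy by more than $1/r$. Hence, in norm,
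\begin{equation}\label{eq:AA}
Q\,\cC_r(\Psi)\,Q=QA_rA_r^*Q+O(\delta r).
\end{equation}
Define $Y_r=\cC_r(\Psi_*)$, where
\[
\Psi_*(w)=\int_1^\infty\Psi(\lambda w)\frac{d\lambda}\lambda=\int\kappa(p)\Big[\frac\pi2\sgn(p\cdot w)-\Si(p\cdot w)\Big]dp .
\]
Integrating (\ref{eq:AA}) with respect to $dr/r$, we obtain for $\delta R\leq1$
\begin{equation}\label{eq:mono}
Q(Y_R-Y_{r_0})Q=I+O(\delta R),\qquad I=\int_{r_0}^RQA_rA_r^*Q\,\frac{dr}r\geq0 .
\end{equation}

We claim that $\|QY_rQ\|\leq C$. Let $\chi(t,x)=\chi_0(t)\chi_1(x)$ be a smooth cutoff, with $\chi_0$ supported in $[-1,1]$ and equal to one near zero, and with $\chi_1=1$ for $|x|\leq4$. We split $\Psi_*=\Psi_0+\Psi_1+\Psi_2$, where
\[
\Psi_0=\frac\pi2\chi\sgn t,\qquad \Psi_2=\frac\pi2\chi\int\kappa(p)\big[\sgn(p\cdot w)-\sgn t\big]dp .
\]
The function $\Psi_2$ vanishes for $|x|\leq4|t|$. By (\ref{eq:LR}) and dominated convergence, $\cC_r(\Psi_2)$ is bounded and converges in norm as $r\to\infty$. The function $\Psi_1=(1-\chi)\Psi_*-\chi\int\kappa(p)\Si(p\cdot w)dp$ belongs to $\cS$ and satisfies (\ref{eq:Psi1}). Its contribution is bounded by (\ref{eq:av}).

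For $\Psi_0$ we average only over spatial translations, and we expand the resulting spatial kernel in a rapidly convergent sum of products $f\otimes f'$. We are left with terms
\[
\int_0^\infty\chi_0(t)\,e^{ith}Q\,b(f)\,e^{-ith}\,b(f')\,Q\,dt ,
\]
their adjoints, and the analogous integrals over $t<0$. We insert $e^{-ith}=(1+i\partial_t)(1+h)^{-1}e^{-ith}$ and integrate by parts. The result is bounded, since $\|hQ\|\leq1$ and since $\|(1+h)^{-1/2}b(f)Q\|\leq C\|f\|_r$ by (\ref{eq:form}). This proves the claim.

Take the expectation of (\ref{eq:mono}) in $\Omega$ and let $\delta\to0$. We find that $\langle Y_R\rangle$ converges as $R\to\infty$, and that
\[
e(r_0):=\int_{r_0}^\infty\|A_r^*\Omega\|^2\frac{dr}r<\infty .
\]
Since $A_{\lambda\ell}^*=B^\ell(\ph_\lambda)$, Fatou's lemma and continuity in $\lambda$ give $\Pi(\ph_\lambda)\Omega=0$.

By (\ref{eq:mono}) and the claim, $0\leq I\leq C$. Thus $\|I\Omega\|^2\leq C\langle I\rangle\leq Ce(r_0)$, and
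\[
\|Q(Y_R-\langle Y_{r_0}\rangle)\Omega\|\leq\|Q(Y_{r_0}-\langle Y_{r_0}\rangle)\Omega\|+Ce(r_0)^{1/2}+C\delta R .
\]
We choose $R=\lambda\ell$ and $\delta=\Lambda/\ell$, with $\lambda\Lambda\leq1$. We let $\ell\to\infty$ and then $r_0\to\infty$. By ergodicity, $Q$ converges strongly to the projection onto $\Omega$. Since $\cC_R(\Psi_2)$ converges in norm, there is a number $y$ such that
\begin{equation}\label{eq:det}
\limsup_{\ell\to\infty}\|Q(\cC_{\lambda\ell}(\Psi_0+\Psi_1)-y)\Omega\|\leq C\lambda\Lambda .
\end{equation}

It remains to remove $\Psi_0$, which does not depend on $\ph$. Let $\ph^\eps$ be defined by $\wh{\ph^\eps}(\omega,k)=\eps^{-d/2}\wh\ph(\omega,k/\eps)$, and let $\Psi_1^\eps$ be the corresponding function. Subtracting the two bounds (\ref{eq:det}), we obtain a number $y_\eps$ such that
\begin{equation}\label{eq:det2}
\limsup_{\ell\to\infty}\|Q(\cC_{\lambda\ell}(\Psi_1-\Psi_1^\eps)-y_\eps)\Omega\|\leq C_\eps\lambda\Lambda .
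\end{equation}
Choose $\Lambda$ so that $\wh G$ is supported in $|\omega|,|k|\leq\Lambda$. For any $\Psi'\in\cS$, the lattice version of the integral in (\ref{eq:sum}), with $\Psi'$ in place of $\Psi_1$, is $\wh G(\ell H,\ell P)\,\cC_{\lambda\ell}(\Psi')\Omega$. Denote its limit field counterpart by $V_\lambda(\Psi')$. Then (\ref{eq:det2}) gives
\begin{equation}\label{eq:det3}
\lim_{\lambda\to0}V_\lambda(\Psi_1-\Psi_1^\eps)=y_\eps\wh G(0)\Omega .
\end{equation}
By (\ref{eq:av}), $\|V_\lambda(\Psi')\|$ is bounded by a Schwartz norm of $\Psi'$, uniformly in $\lambda\leq1/\Lambda$. By (\ref{eq:loc}), $V_\lambda(\Psi')$ does not change if we multiply $\Psi'$ by $\zeta(t,x)=\chi_2(x/\sqrt{1+t^2})$, where $\chi_2\in C_c^\infty(\{|x|<3\})$ equals one for $|x|\leq2$. For the same reason we may replace $\Psi_1^\eps$ by the function
\[
\frac\pi2(1-\chi_0(t))\sgn t-\int\kappa(p)\Si(\omega t-\eps k\cdot x)\,dp ,
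\]
which agrees with it for $|x|\leq4|t|$. After multiplication by $\zeta$, this function converges in $\cS$ to $\zeta(t,x)\Psi_1(t,0)$ as $\eps\to0$. Hence $y_\eps$ converges, and (\ref{eq:det3}) also holds with $\Psi_1^\eps$ replaced by $\zeta\Psi_1(t,0)$. We finally rename $\Psi_1(t,x)-\chi_1(x/\sqrt{1+t^2})\Psi_1(t,0)$ as $\Psi_1$, and $\lim_{\eps\to0}y_\eps$ as $y$. This preserves (\ref{eq:Psi1}) and proves (\ref{eq:sum}).
\end{proof}

The \emph{spectrum} of a tempered distribution $T(z)=\int e^{ip\cdot z}\wt T(p)dp$ is the support of $\wt T$, and similarly for several variables. We write $T(t;k)=\int e^{ik\cdot x}T(t,x)dx$ and
\[
\Gamma_V=\{0\leq\omega\leq V|k|\},\qquad\Gamma=\Gamma_1 .
\]
The following lemma is a variant of the double cone theorem \cite{Bo}.

\begin{lemma}\label{lm:speed}
Let $T\in\cS'(\bR^{1+d})$ be supported in $\{|x|\leq V|t|+r\}$. If its spectrum does not meet $\{k=0,\ \omega\neq0\}$, then the spectrum is contained in $\{|\omega|\leq V|k|\}$.
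\end{lemma}

\begin{proof}
After convolution with a function in $C_c^\infty$, we may assume that $T$ is smooth and polynomially bounded. For a unit vector $e$, the moment $T_n(t)=\int(e\cdot x)^nT(t,x)dx$ has spectrum in $\{0\}$, so it is a polynomial. Given $V'>V$, there are $C,M,r'$, independent of $n$, such that
\[
|T_n(t)|\leq CV'^n|t\pm ir'|^{n+M}\qquad(t\in\bR).
\]
By the maximum principle, this bound extends to $\pm\operatorname{Im}t\geq0$. Summing the Taylor series in $k$, we see that $T(t;k)$ is an entire function of $t$ of exponential type at most $V'|k|$. It is polynomially bounded for real $t$, so the Paley-Wiener theorem applies.
\end{proof}

We apply Lemma \ref{lm:speed} to $T(z)=\sum_a\langle[\Pi_a(0),\Pi_a(z)]\rangle$. Its hypothesis holds by the first assertion of Lemma \ref{lm:sum}. We obtain
\begin{equation}\label{eq:Gamma}
\operatorname{supp}\Sigma\subset\Gamma .
\end{equation}
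Let $\nu'_k$ be the sum of $\nu_k$ and the reflection of $\nu_{-k}$ under $\omega\mapsto-\omega$. For $n\geq0$, the moment $\int\omega^{n+1}\nu_k'(d\omega)$ is proportional to $\partial_t^nT(0;k)$. This is a polynomial in $k$ by (\ref{eq:loc}). It is bounded by $C|k|^{n+1}$ and is therefore homogeneous of degree $n+1$. These moments determine $\nu_k'$, and we conclude that
\begin{equation}\label{eq:hom}
\nu_{\lambda k}(\lambda\,\cdot)=\nu_k\qquad\text{for every $\lambda>0$ and almost every $k$.}
\end{equation}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We have to show that the commutators of the limit fields are multiples of the identity. We use two elementary facts about a tempered distribution $T(\tau,y)$ whose spectrum lies in $\{|\omega|\leq C|k|\}$, where $\omega$ is dual to the group of variables $\tau$ and $k$ is dual to $y$.
\begin{itemize}
\item[(A)] $T$ is a smooth function of $\tau$ with values in $\cS'$. Its value on a test function is bounded by a fixed Schwartz norm times a power of $1+|\tau|$.
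\item[(B)] If $T$ vanishes for small $|\tau|$, then $T=0$.
\end{itemize}
For (A), insert a smooth cutoff in $\omega/\sqrt{1+|k|^2}$. For (B), smear $y$ with a function of compact spectrum, which gives an entire function of $\tau$. We also use that a distribution of order less than $N$, supported in the zero set of a smooth function $\cA$, is annihilated by $\cA^N$ \cite[Theorem 2.3.3]{Ho}.

The first lemma describes a commutator along rays of velocity $\xi$. It is a support theorem for a Radon transform.

\begin{lemma}\label{lm:ray}
Let $\Xi(z,z')$ be a tempered distribution, possibly with values in a Hilbert space, supported in $\{|x-x'|\leq V|t-t'|\}$. Assume that every point $(p,p')$ of its spectrum satisfies $\omega+\omega'\geq0$, and $p\in\Gamma_V$ or $p'\in\Gamma_V$. For a large integer $M$,
\[
S(z,t,\xi)=t^M|t|^d\,\Xi\big(z+t(1,\xi),z\big)
\]
is a tempered distribution, continuous in $t$ and supported in $|\xi|\leq V$. Let $\sigma(E,q,\mu,\xi)$ be its Fourier transform in $(z,t)$, with $(E,q)$ dual to $z$ and $\mu$ dual to $t$. On the support of $\sigma$ we have $E\geq0$ and
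\begin{equation}\label{eq:ray}
E|\xi|/V-\xi\cdot q\leq\mu\leq E(1-|\xi|/V).
\end{equation}
\end{lemma}

\begin{proof}
Let $T(w,z)=\Xi(z+w,z)$ with $w=(t,x)$. The dual variables are $p$ and $(E,q)=p+p'$. On the spectrum of $T$,
\begin{equation}\label{eq:ab}
\min\{0,E-V|q-k|\}\leq\omega\leq\max\{V|k|,E\}.
\end{equation}
By (A), $T$ is smooth in $t$. For $t\neq0$ and smooth $\beta$, the definition of $S$ reads
\[
S(z,t,\beta)=t^M\int\beta(x/t)\,T(t,x,z)\,dx .
\]
We may cut $\beta$ off outside $|\xi|\leq2V$. By (A), the integral is then bounded by $C(|t|^{-M_0}+|t|^{M_0})\|\beta\|_{C^{M_0}}$ for some $M_0$. Any $M>M_0$ will do.

Now smear $z$ with a function whose Fourier transform is supported close to a given point $(E,q)$, and fix $k$. Let $U$ be a slightly enlarged version of the interval (\ref{eq:ab}). The function $t\mapsto\int x^\alpha e^{ik\cdot x}T\,dx$ has spectrum in $U$. Multiplying it by $t^{M-|\alpha|}$ gives $S(t,\xi^\alpha e^{itk\cdot\xi})$. This is bounded near $t=0$, so it is entire. It obeys Paley-Wiener bounds with the same exponential rates, so it also has spectrum in $U$. By polynomial approximation, the same holds with $\xi^\alpha$ replaced by any smooth function.

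Hence (\ref{eq:ab}) holds on the support of $\sigma$ with $\omega$ replaced by $\mu+\xi\cdot k$, for every $k$. Let $e$ be a unit vector with $\xi=|\xi|e$. The choices $k=Ee/V$ and $k=q-Ee/V$ give (\ref{eq:ray}).
\end{proof}

From now on we write the base point of a ray as $z=(s,x)$. For $\xi\neq0$, the components of $x$ along and orthogonal to $\xi$ are denoted by $x_\parallel$ and $x_\perp$, and similarly for $q$. Locally, these coordinates can be chosen to depend smoothly on $\xi$.

\begin{lemma}\label{lm:three}
For each ordering $ijk$ of $\{1,2,3\}$, let $W_{ijk}(z_1,z_2,z_3)$ be a translation invariant tempered distribution. Assume that, for some $V>0$:
\begin{itemize}
\item[(a)] exchanging two neighbouring indices $m,n$ does not change $W$ on $\{|x_m-x_n|>V|t_m-t_n|\}$;
\item[(b)] on the spectrum of $W_{ijk}$ we have $-p_i\in\Gamma_V$ and $p_k\in\Gamma_V$;
\item[(c)] $W_{ijk}(F_1\otimes F_2\otimes F_3)$ tends to zero if $F_i$ or $F_k$ is convolved in time with $\delta u(\delta t)$, where $u\in\cS$ and $\delta\to0$.
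\end{itemize}
Then all $W_{ijk}$ vanish on the set where $x_1,x_2,x_3$ are not collinear.
\end{lemma}

\begin{proof}
Let $\cA$ be the squared area of the triangle $x_1x_2x_3$, which is a polynomial. Let $N$ exceed the orders of the $W_{ijk}$. The distributions $W'=\cA^NW$ again satisfy (a)--(c). We show that if $W'$ satisfies (a) and (b) with some $V$, then it does so with $V/2$.

Let $\Xi=W'_{123}-W'_{132}$ and $\Xi'=W'_{231}-W'_{321}$, and put $z_1=0$. Lemma \ref{lm:ray} applies to $\Xi$ and to the complex conjugate of $\Xi'$. Let $S$ and $S'$ be the distributions associated with $\Xi$ and $\Xi'$. Restrict $\xi$ to a small ball whose closure lies in $\{|\xi|>V/2\}$. By (\ref{eq:ray}) we have $|E|(2|\xi|/V-1)\leq|\xi\cdot q|$. Thus
\[
|E|+|\mu|\leq C|q_\parallel|
\]
on the spectra of $S$ and $S'$. By (a), $S-S'$ vanishes for $|x|>V|s|+2V|t|$. We smear $(x_\perp,\xi)$ with a test function supported away from $x_\perp=0$, and apply (B) with $\tau=(s,t)$ and $y=x_\parallel$. This shows that $S=S'$ for $x_\perp\neq0$. In the original variables,
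\[
\Xi=\Xi'\qquad\text{on }\{\cA\neq0,\ |x_2-x_3|>V|t_2-t_3|/2\}.
\]
This set is invariant under translations of $t_1$. Since $\omega_1\leq0$ for $\Xi$ and $\omega_1\geq0$ for $\Xi'$, both have only the frequency $\omega_1=0$ there. By (c), both vanish there.

It follows that, on $\{|x_2-x_3|>V|t_2-t_3|/2\}$, the corresponding differences of $W$ are supported in $\{\cA=0\}$. They are annihilated by $\cA^N$. The other pairs of indices are treated in the same way, so $W'$ satisfies (a) with $V/2$.

Next, smear $W'_{123}-W'_{231}$ with compactly supported functions of $z_2$ and $z_3$. The result is supported in $|x_1|\leq V|t_1|/2+r$ for some $r$, and its spectrum lies in $|\omega_1|\leq V|k_1|$. By Lemma \ref{lm:speed}, the spectrum lies in $|\omega_1|\leq V|k_1|/2$. The two terms have frequencies of opposite sign, so this holds for each of them. This proves (b) with $V/2$.

Iterating, we find that $W'_{ijk}$ has only the frequency zero in $t_k$. By (c), $W'=0$.
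\end{proof}

The last lemma replaces the Reeh-Schlieder theorem. A \emph{local polynomial} is a finite sum of products of fields smeared with compactly supported kernels. A constant term is allowed.

\begin{lemma}\label{lm:sep}
If a local polynomial $A$ satisfies $A\Omega=0$, then $A=0$ on $\cD$.
\end{lemma}

\begin{proof}
For $\Phi\in\cD$ let $T(z)=\langle\Phi,[A,\Pi(z)]\Omega\rangle=\langle A^*\Phi,\Pi(z)\Omega\rangle$. By (\ref{eq:loc}), $T$ vanishes for $|t|<1$ and $|x|>r$ if $r$ is large. Its frequencies are non-negative, so it vanishes for all $t$ when $|x|>r$. Hence $\wt T$ is entire in $k$. By (\ref{eq:Gamma}) it vanishes for $|k|<\omega$, so it is supported in $\omega=0$. Then $T=0$ by (\ref{eq:nu}). Thus, for $F\in C_c^\infty$, the local polynomial $[A,\Pi(F)]$ also annihilates $\Omega$. By induction on $n$, $A\Pi(F_1)\cdots\Pi(F_n)\Omega=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
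Fix $a,b$. Let $X(z,z')=i[\Pi_a(z),\Pi_b(z')]$, and let $X(K)$ denote $X$ smeared with a kernel $K$. By (\ref{eq:loc}) and (\ref{eq:Gamma}), Lemma \ref{lm:ray} applies to $\Xi=X\Omega$ with $V=1$. Let $S$ and $\sigma$ be the resulting vector-valued distributions. The variables $(E,q)$ are the energy and momentum of the vector. The proof has six steps.

\medskip

{\it Step 1. Energy and momentum of the commutator.} The vectors $X(K)\Omega$ have energy and momentum in $\Gamma$.

\medskip

Let $\Phi\in\cD$ have energy and momentum in $\{|E-1|\leq\frac1{10},\ |q|\leq\frac1{10}\}$. Then $\langle\Phi,X(z+w,z)\Omega\rangle$ is smooth in $z$, and we can put $T(w)=\langle\Phi,X(w,0)\Omega\rangle$. We show that $T=0$.

The two terms of the commutator have spectra in the two bands
\begin{equation}\label{eq:bands}
0\leq\omega\leq|k|\qquad\text{and}\qquad\tfrac45-|k|\leq\omega\leq\tfrac{11}{10}.
\end{equation}
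By Lemma \ref{lm:ray},
\begin{equation}\label{eq:rep}
T(t;k)=t^{-M}\int e^{it(\mu+\xi\cdot k)}\sigma_\Phi(\mu,\xi)\,d\mu\,d\xi ,
\end{equation}
where the distribution $\sigma_\Phi$ is supported in $\frac45|\xi|\leq\mu\leq\frac{11}{10}$. Let $M_1$ be its order.

By (\ref{eq:bands}), the moment $T_\alpha(t)=\int x^\alpha T(t,x)dx$ has spectrum in $\{0\}\cup[\frac45,\frac{11}{10}]$. Let $\theta\in C_c^\infty(\bR)$ equal one near zero. The value of $\wt T_\alpha$ on $\omega^n\theta(\omega/\delta)$ is independent of $\delta$, for small $\delta$. If $|\alpha|\geq M$, then by (\ref{eq:rep}) it is proportional to
\[
\int\sigma_\Phi(\mu,\xi)\,\xi^\alpha\,\partial_\mu^{|\alpha|-M}\big(\mu^n\theta(\mu/\delta)\big)\,d\mu\,d\xi=O(\delta^{n+M-M_1}),
\]
because only $|\xi|\leq C\delta$ contributes. It therefore vanishes for $n>M_1$. Only finitely many $\alpha$ have $|\alpha|<M$. So there is a single $n_0$ such that $\omega^{n_0}\wt T_\alpha$ vanishes near zero for all $\alpha$.

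For $|k|\leq\frac14$ the bands (\ref{eq:bands}) lie in $[0,\frac14]$ and $[\frac12,2]$. Surround these intervals by disjoint closed discs. For fixed $t$, let $u(\omega)=\omega^{n_0}e^{i\omega t}$ near the first disc and $u=0$ near the second. Set
\[
f(k)=\int u(\omega)\wt T(\omega,k)\,d\omega .
\]
We have just shown that all derivatives of $f$ vanish at $k=0$.

We claim that $f$ is real analytic. Recall the Bernstein-Walsh theorem \cite{Le}: on a union of two disjoint closed discs, or on a closed real ball, a function is approximated by polynomials of degree $m$ with error $O(e^{-cm})$ if and only if it extends holomorphically to a neighbourhood. Thus $u$ has such approximations. The bound on $T(t;k)$ is polynomial in $t$, uniformly in $|k|\leq\frac14$. By (\ref{eq:rep}), $\int\omega^m\wt T(\omega,k)d\omega$ is a polynomial in $k$ of degree at most $m+M$. So $f$ also has such approximations, and the claim follows. We conclude that $f=0$ for all $t$.

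Hence, for $|k|<\frac14$, the first band is supported in $\omega=0$. The same holds for all translates of $\Phi$. The first band comes from $\langle\Pi_b(G)^*\Phi,\Pi_a(F)\Omega\rangle$, which has no mass at $\omega=0$ by (\ref{eq:nu}). So it vanishes for $|k|<\frac14$. Exchanging the two fields, we find that the second band vanishes for $|k|<\frac14-\frac1{10}$. Thus $T(t;k)=0$ for small $k$. It is entire in $k$, so $T=0$.

This argument is invariant under dilations. Hence $X(K)\Omega$ has no spectral weight near $\{q=0,\ E>0\}$. For real $K\in C_c^\infty$, we apply Lemma \ref{lm:speed} to the expectation of the commutator of $X(K)$ with its translates. This proves Step 1.

\medskip

{\it Step 2. Propagation along lines.} On the support of $\sigma$, for $\xi\neq0$,
\begin{equation}\label{eq:S}
0\leq E\leq|q_\parallel|,\qquad-\xi\cdot q\leq\mu\leq E .
\end{equation}

\medskip

Only $E\leq|q_\parallel|$ is new. We introduce the Taylor coefficients
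\begin{equation}\label{eq:O}
O(z)=O_{\alpha,n}(z)=\partial_t^n\int y^\alpha X\big(z+(t,y),z\big)\,dy\,\Big|_{t=0}.
\end{equation}
They are obtained as limits of local polynomials, by smearing $t$ with an approximate identity. By (A), the limits $O\Omega$ and $\Pi O\Omega$ exist as vector-valued tempered distributions.

For $O\Pi\Omega$ we use the Jacobi identity. With $\Pi_j$ denoting a field at the point $z_j$, it gives
\[
[\Pi_1,\Pi_2]\Pi_3\Omega=\Pi_3[\Pi_1,\Pi_2]\Omega+[\Pi_1,[\Pi_2,\Pi_3]]\Omega-[\Pi_2,[\Pi_1,\Pi_3]]\Omega .
\]
By (\ref{eq:Gamma}) and Step 1, one of $p_1$, $p_2$, $p_1+p_3$, $p_2+p_3$ lies in $\Gamma$ at each point of the spectrum of the right side. In every case $|\omega_1|\leq C(|k_1|+|p_1+p_2|+|p_3|)$. So (A) applies, and $O\Pi\Omega$ exists too.

Let $A_1=\partial_sO$, $A_2=\Pi_a$, $A_3=\Pi_b$, and define
\[
W_{ijk}=\langle A_i\Omega,A_jA_k\Omega\rangle=\langle A_jA_i\Omega,A_k\Omega\rangle .
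\]
Conditions (a) and (b) of Lemma \ref{lm:three} hold by (\ref{eq:loc}), (\ref{eq:Gamma}) and Step 1. Condition (c) holds because all $A_j(F)\Omega$ are orthogonal to $\ker H$.

By that lemma, $\langle A_1(0)\Omega,S(z,t,\xi)\rangle$ is supported in $x_\perp=0$, for $\xi\neq0$. Its Fourier transform in $z$ is therefore a polynomial in $q_\perp$. It vanishes for $E>|q|$ by Step 1, and hence for $E>|q_\parallel|$.

Let $\Phi$ be the value of $\sigma$ on a test function with compact support in $\{\xi\neq0,\ E>|q_\parallel|\}$. We have shown that $\Phi$ is orthogonal to all vectors $HO_{\alpha,n}(G)\Omega$. Its energy is bounded away from zero, so it is orthogonal to all $O_{\alpha,n}(G)\Omega$.

On the other hand, the closed span of these vectors contains every $X(K)\Omega$. Indeed, if $\wh G\in C_c^\infty$, the integral in (\ref{eq:O}), smeared with $G$ and applied to $\Omega$, is entire in $t$ by (\ref{eq:ab}). It is thus the sum of its Taylor series, and polynomials in $y$ are dense on compact sets. Hence $\Phi=0$, which proves (\ref{eq:S}).

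\medskip

{\it Step 3. Orthogonality of different lines.} Consider the operator
\[
\cL=(\partial_t+\partial_{t'})^2+\big((x-x')\cdot(\nabla_x+\nabla_{x'})\big)^2
\]
on kernels $K(z,z')$. If $K$ is supported in $\{x\neq x'\}$, the \emph{lines of $K$} are the lines through $x$ and $x'$, for $(z,z')\in\operatorname{supp}K$. There is an $N$ such that
\begin{equation}\label{eq:orth}
X(\cL^NK)\Omega\perp X(\cL^NK')\Omega
\end{equation}
whenever $K,K'\in C_c^\infty(\{x\neq x'\})$ have no line in common.

\medskip

Let $\cG=\langle S(0,t',\xi'),S(z,t,\xi)\rangle$, for $\xi,\xi'\neq0$. By (\ref{eq:S}), its spectrum in $z$ satisfies
\begin{equation}\label{eq:G}
0\leq E\leq\min\Big\{\frac{|\xi\cdot q|}{|\xi|},\frac{|\xi'\cdot q|}{|\xi'|}\Big\},\qquad\xi\cdot q\geq-E,\qquad\xi'\cdot q\geq-E .
\end{equation}
The spectrum of $\overline\cG$ is the reflected set. Since $X$ is symmetric, $\cG-\overline\cG$ is the expectation of a commutator. It vanishes for $|x|>|s|+2|t|+2|t'|$.

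First let $(\xi,\xi')$ be close to a pair of non-parallel vectors. Write $x=y\xi+y'\xi'+y''$ with $y''\perp\xi,\xi'$. The variables dual to $y$ and $y'$ are $\xi\cdot q$ and $\xi'\cdot q$. Smearing $\cG-\overline\cG$ with a compactly supported function of $(t,\xi,t',\xi')$ gives a distribution $T(s,y,y',y'')$. For $|s|<1$ it has bounded spatial support.

We apply (B) once in the variables $(s,y)$ and once in $(s,y')$. This shows that the spatial support of $T$ is bounded uniformly in $s$. Hence $\wt T$ is entire in the momenta. By (\ref{eq:G}) it vanishes for $E\neq0$ and small momenta, so it is supported in $E=0$. There (\ref{eq:G}) forces $(\xi\cdot q)(\xi'\cdot q)\geq0$. So $\wt T$ vanishes on an open set of momenta, and $T=0$.

Thus $\cG-\overline\cG$ is supported where $\xi$ and $\xi'$ are parallel. By (\ref{eq:S}), its frequencies in $s$, $t$ and $t'$ are then bounded by $C|q_\parallel|$. By (B), with $\tau=(s,t,t')$ and $y=x_\parallel$, it vanishes for $x_\perp\neq0$.

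We have shown that $\cG=\overline\cG$ if $\xi$ and $\xi'$ are not parallel, or if $x_\perp\neq0$. These are exactly the cases in which the lines $x+\bR\xi$ and $\bR\xi'$ differ. Both regions are invariant under time translations and under translations of $x$ along $\xi$. Comparing (\ref{eq:G}) with its reflection, we find $E=\xi\cdot q=0$ there. So $\cG$ is a polynomial in these two directions, and its degree is bounded because $\cG$ is tempered. In the present coordinates $\cL=\partial_s^2+t^2(\xi\cdot\nabla_x)^2$, and (\ref{eq:orth}) follows.

\medskip

{\it Step 4. Decomposition into tubes.} We have $HX(K)\Omega=0$ for all $K$, and $S$ is a polynomial in $t$.

\medskip

We first prove that $X(\cL^NK)\Omega=0$ for $K\in C_c^\infty(\{x\neq x'\})$. By a partition of unity and a permutation of the axes, we may assume that $x_1\neq x_1'$ on the support of $K$. Write $x=(x_1,\bar x)$. For $\eta,\zeta\in\bR^{d-1}$ and $0<\eps<1$, define
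\[
J(t,x)=\big(t,x_1,(\bar x-\eta-\zeta x_1)/\eps\big),\qquad\theta_{\eta\zeta}(x)=\theta\big((\bar x-\eta-\zeta x_1)/\eps\big),
\]
where $\theta\in C_c^\infty(\bR^{d-1})$ has integral one. Then
\[
K=\eps^{-2(d-1)}\int K_{\eta\zeta}\,d\eta\,d\zeta,\qquad K_{\eta\zeta}=|x_1-x_1'|^{d-1}\theta_{\eta\zeta}(x)\theta_{\eta\zeta}(x')K .
\]
The integral extends over a bounded set. The lines of $K_{\eta\zeta}$ have intercept and slope within $O(\eps)$ of $(\eta,\zeta)$. By (\ref{eq:orth}) and the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:tubes}
\|X(\cL^NK)\Omega\|^2\leq C\eps^{-2(d-1)}\int\|X(\cL^NK_{\eta\zeta})\Omega\|^2\,d\eta\,d\zeta .
\end{equation}

The operator $\cL$ commutes with affine changes of the spatial coordinates. Therefore $\cL^NK_{\eta\zeta}=K^\sharp\circ(J\times J)$, where $K^\sharp$ stays in a bounded subset of $C_c^\infty$. A Fourier series gives $K^\sharp=\sum c_{mn}F_m\otimes F_n$. The $F_m$ are plane waves times a fixed cutoff, and the $c_{mn}$ decay rapidly, uniformly in $\eps,\eta,\zeta$.

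Put $\gamma_\eps(F,\zeta)=\eps^{-(d-1)}\sum_a\|\Pi_a(F\circ J)\Omega\|^2$. We have $\|F\circ J\|_3=\eps^{(d-1)/2}\|F\|_3$. Using (\ref{eq:L2}) for three of the four factors in the squared norm, we obtain
\begin{equation}\label{eq:gain}
\eps^{-2(d-1)}\|\Pi(G\circ J)\Pi(F\circ J)\Omega\|^2\leq C\|G\|_3^2\|F\|_3\,\gamma_\eps(F,\zeta)^{1/2}.
\end{equation}
By (\ref{eq:nu}), (\ref{eq:hom}) and a change of variables,
\[
\gamma_\eps(F,\zeta)=\int|\wh F(\omega/\eps,k)|^2\,\frac\omega\eps\,\nu_{(\eps k_1-\zeta\cdot\bar k,\,\bar k)}(d\omega)\,dk
\leq C_F\int\frac{h_\eps(\eps k_1-\zeta\cdot\bar k,\bar k)}{(1+|k|)^{d+1}}\,dk .
\]
Here $C_F$ is the square of a Schwartz norm of $F$, and
\[
h_\eps(k)=\int(1+\omega/\eps)^{-1}\nu_k(d\omega).
\]
The functions $h_\eps$ are uniformly bounded. They tend to zero pointwise, because $\nu_k$ is a finite measure on $(0,\infty)$. For $\bar k\neq0$, integration over $\zeta$ averages the first argument of $h_\eps$ with a bounded density. By dominated convergence, the integral of $\gamma_\eps(F,\zeta)$ over a bounded set of $\zeta$ tends to zero. With (\ref{eq:gain}) and the rapid decay of $c_{mn}$, the right side of (\ref{eq:tubes}) tends to zero.

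Thus $\cL^NX\Omega=0$ on $\{x\neq x'\}$. This means that $E=\xi\cdot q=0$ on the support of $\sigma$, for $\xi\neq0$. In particular, ${\bf 1}(H>0)X\Omega$ is supported in $x=x'$. For $F,G\in C_c^\infty$, the vector
\[
{\bf 1}(H>0)\,X(e^{ik\cdot x}F\otimes e^{-ik\cdot x}G)\,\Omega
\]
is therefore a polynomial in $k$. It is bounded by (\ref{eq:L2}), and hence constant. As above, the mean of $\|\Pi(e^{\pm ik\cdot x}F)\Omega\|^2$ over $|k|\leq1/\eps$ is at most
\[
C_F\int_{|k|\leq1}\int\frac{h_\eps(k+\eps k')}{(1+|k'|)^{d+1}}\,dk'\,dk ,
\]
which tends to zero. Estimating as in (\ref{eq:gain}), we find that the constant vanishes.

So $E=\xi\cdot q=0$ on the whole support of $\sigma$. By (\ref{eq:ray}) also $\mu=0$, and Step 4 follows.

\medskip

{\it Step 5. Scale invariance.} We have $O_{\alpha,n}\Omega=0$ unless $n=|\alpha|-1$.

\medskip

Put $j=n+1-|\alpha|$ and $O=O_{\alpha,n}$. By Step 4, the integral in (\ref{eq:O}), applied to $\Omega$, is a polynomial in $t$ and does not depend on $s$. Choose a real $\psi\in C_c^\infty(-1,1)$ such that $\int\psi f\,dt=f^{(n)}(0)$ for all polynomials $f$ up to that degree. Let $\Psi(t,y)=\psi(t)y^\alpha\chi_1(y)$, with $\chi_1$ as in the proof of Lemma \ref{lm:sum}. Let $u\in C_c^\infty(\bR)$ be real with integral one. For real $g\in C_c^\infty(\bR^d)$ define
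\[
O(g)=X(K),\qquad K(z+w,z)=\lambda^{-j-1}u(s/\lambda)\,g(x)\,\Psi(w/\lambda).
\]
On $\Omega$ this agrees with (\ref{eq:O}) smeared with $g$, for all $\lambda$ and $u$. By Lemma \ref{lm:sep}, the symmetric operator $O(g)$ is itself independent of $\lambda$ and $u$. In particular it commutes with time translations, and it preserves $\cD_0=\cD\cap\ker H$.

Suppose that $g$ is supported in a ball of radius $\lambda$. We expand the smooth factors of $K$ other than $g$ in a Fourier series, and apply (\ref{eq:L2}). Since $\|\cdot\|_2$ contains no spatial derivatives, we obtain
\begin{equation}\label{eq:static}
\|O(g)\phi\|\leq C\lambda^{d-j}\|g\|_\infty\|\phi\|\qquad(\phi\in\cD_0).
\end{equation}

If $j<0$, we split a given $g$ into $O(\lambda^{-d})$ pieces supported in balls of radius $\lambda$. This gives $\|O(g)\Omega\|\leq C\lambda^{-j}$, and we let $\lambda\to0$.

If $j>0$, take $\lambda$ large. Choose $c\lambda^d$ translates $g_m$ of $g$ inside a ball of radius $\lambda$, so far apart that the $O(g_m)$ commute. By (\ref{eq:static}), they extend to commuting bounded self-adjoint operators on the closure of $\cD_0$, and $\|\sum_m\pm O(g_m)\|\leq C\lambda^{d-j}$ for all choices of signs. By the spectral theorem,
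\[
\sum_m|O(g_m)|\leq C\lambda^{d-j}.
\]
Translation invariance gives $\langle|O(g)|\rangle\leq C\lambda^{-j}$, and we let $\lambda\to\infty$.

\medskip

{\it Step 6. Identification of the limit.} The commutators of the limit fields are multiples of the identity. They are scale invariant and do not depend on the subsequence.

\medskip

By Step 5, the vector-valued distribution
\[
R_{ab}(z,\xi)=t|t|^d\,i\big[\Pi_a(z+t(1,\xi)),\Pi_b(z)\big]\Omega
\]
does not depend on $t\neq0$, and its integral over $\xi$ vanishes. Antisymmetry of the commutator gives $R_{ab}(z,\xi)=R_{ba}(z+t(1,\xi),\xi)$. Letting $t\to0$, we find $R_{ab}=R_{ba}$. By polarization it suffices to treat $R=R_{aa}$, with $B_a$ replaced by a real linear combination $B$.

We evaluate the integral in (\ref{eq:sum}). We use (\ref{eq:Psi1}), the identity $\int R\,d\xi=0$, and Frullani's formula
\[
\int_\bR\big[\Si(c_1t)-\Si(c_2t)\big]\frac{dt}t=\pi\log(c_1/c_2)\qquad(c_1,c_2>0).
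\]
The integral turns out to be independent of $\lambda$, and (\ref{eq:sum}) becomes
\[
-\pi\int\kappa(p)\int G(z)R(z,\xi)\log(1-k\cdot\xi/\omega)\,d\xi\,dz\,dp=y\,\wh G(0)\,\Omega .
\]
Let $\kappa$ concentrate at a point. For $|\eta|<\frac14$, it follows that $\int R(z,\xi)\log(1-\eta\cdot\xi)d\xi$ is a multiple of $\Omega$, independent of $z$ and of the subsequence. Expanding in $\eta$, we obtain the same for all moments of $R$, and thus for $R$ itself.

Hence $X(K)\Omega=\langle X(K)\rangle\Omega$. By Lemma \ref{lm:sep}, $X(K)=\langle X(K)\rangle$ on $\cD$ for compactly supported $K$, and by continuity for all $K\in\cS$. This proves Step 6.

\medskip

To conclude, let $F^\delta$ be obtained from $F$ by a smooth cutoff to frequencies $\omega\geq\delta$. Then $\Pi(F^\delta)^*\Omega=0$. By (\ref{eq:nu}), $\Pi(F^\delta)\Omega\to\Pi(F)\Omega$ as $\delta\to0$. Therefore
\[
[\Pi_a(G),\Pi_b(F^\delta)]=\langle\Pi_a(G)\Pi_b(F^\delta)\rangle\longrightarrow\langle\Pi_a(G)\Pi_b(F)\rangle .
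\]
So $\Sigma$ is determined by the commutators. It is homogeneous of degree $d+1$ and independent of the subsequence. By (\ref{eq:nu}) and (\ref{eq:Gamma}), it is concentrated on $\{0<\omega\leq|k|\}$.

In a moment of order $n$, we replace $F_n$ by $F_n^\delta$, commute the last factor to the left, and let $\delta\to0$. By induction this gives the right side of (\ref{eq:wick}). All convergent subsequences have the same limit, and the theorem follows.
\end{proof}

\appendix

\section{Lattice Bose Gases}\label{app}

We prove Corollary \ref{cor:bose}. In this appendix all operators act on the lattice.

\medskip

{\it Bounded susceptibility.} Let $H_L$ be the Hamiltonian on a torus, with ground state energy $E_L$. In the occupation number basis its off-diagonal entries are non-positive. Multiplying the hopping terms along the bonds $(x,x+e_m)$ by phases $e^{\pm if(x)}$ therefore cannot lower the ground state energy. Expanding the phases to second order gives
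\begin{equation}\label{eq:fin}
\sum_xf(x)B(0,x)\leq H_L-E_L+C_0\sum_xf(x)^2
\end{equation}
for $B=j_m$.

In case (ii) we use the spin operators $S^1=\operatorname{Re}a$, $S^2=-\operatorname{Im}a$ and $S^3=n-\frac12$. Up to a constant,
\[
H_L=\sum_{x,m}\big[(S^1_x-S^1_{x+e_m})^2+(S^2_x-S^2_{x+e_m})^2+\Delta(S^3_x+S^3_{x+e_m})^2\big].
\]
Gaussian domination \cite{DLS,KLS,KK} states that the ground state energy does not decrease if arbitrary real numbers $f_m(x)$ are subtracted inside the squares of any one of the three types. This gives (\ref{eq:fin}) for $B=n_0+n_{e_m}-1$, and for the real and imaginary parts of $a_{e_m}-a_0$.

For local $A$, (\ref{eq:fin}) implies
\begin{equation}\label{eq:lim}
\Big\langle A^*\Big([H,A]+\Big(C_0\sum_xf(x)^2-\sum_xf(x)B(0,x)\Big)A\Big)\Big\rangle\geq0 ,
\end{equation}
and this passes to limit states. Since the vectors $A\Omega$ form a core for $H$, (\ref{eq:lim}) is equivalent to (\ref{eq:E}).

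A measurable set of ergodic components corresponds to a projection $Q$ in the commutant of the observables. In a ground state representation $Q$ commutes with $H$ \cite[Proposition 5.3.19]{BR}. Evaluating (\ref{eq:E}) on $AQ\Omega$ shows that the integral of (\ref{eq:lim}) over this set is non-negative. By separability, almost every component satisfies (\ref{eq:E}).

\medskip

{\it Sharp times.} Let $h=\ell H$. If $Z$ is $\cN^\ell(f,t)$ or $\Theta^\ell(f,t)$, a direct computation gives $\|[Z,[Z,h]]\|\leq C$. Since $e^{\mp iZ}he^{\pm iZ}\geq0$, we obtain
\begin{equation}\label{eq:Z}
\pm i[h,Z]\leq C(h+1),\qquad\langle ZhZ\rangle\leq C .
\end{equation}
These bounds extend to real linear combinations.

Let $u$ be real, with $\wh u\in C_c^\infty$ and integral one. Put $Z_\delta=\int u(s)e^{i\delta sh}Ze^{-i\delta sh}ds$. By (\ref{eq:Z}),
\[
\pm(Z-Z_\delta)\leq C\delta(h+1),\qquad\|(Z-Z_\delta)\Omega\|^2\leq C\delta .
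\]
By (\ref{eq:Z}) and Gronwall's lemma, $e^{-isZ}(h+1)e^{isZ}\leq e^{C|s|}(h+1)$, and the same holds for $Z_\delta$. Duhamel's formula now shows that replacing each $Z_j^\ell$ by its time average changes the expectation in (\ref{eq:clt}) by $O(\delta)$, uniformly in $\ell$.

For the operators in the corollary, $Z_\delta$ is a finite sum of fields $B^\ell(F^\ell)$, where $B$ satisfies (\ref{eq:E}), the frequencies of $F^\ell$ are bounded by $C/\delta$, and $F^\ell$ converges in $\cS$. For the increments this is the continuity equation. For $\cN^\ell$ in (ii) we take $B=n_0+n_{e_1}-1$ and divide $\wh f$ by $1+e^{-ik_1/\ell}$. For $\Theta^\ell$ we take $B=\vartheta_{e_m}-\vartheta_0$ and write $f$ as a discrete divergence, which is possible because $\wh f$ vanishes near zero.

By (\ref{eq:band}), a product of $n$ such fields has expectation at most $C_\delta^n\sqrt{n!}$. We may therefore expand the exponentials and apply Theorem \ref{thm:main} term by term. This proves (\ref{eq:clt}) for the time averages, and we let $\delta\to0$.

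\medskip

{\it Variances.} By (\ref{eq:nu}) and (\ref{eq:Gamma}), the marginal of $\Sigma_{aa}$ in $k$ is at most $C|k|\,dk$. With the representations just given, this yields the two upper bounds in (\ref{eq:var}). The lower bounds follow from the uncertainty principle, as in \cite{PS}. Indeed,
\[
\lim_{\ell\to\infty}\big\langle[\cN^\ell(f,t),\Theta^\ell(g,t)]\big\rangle=i\sqrt{\rho_0}\int fg ,
\]
so the product of the two limiting variances is at least $\frac14\rho_0(\int fg)^2$. We choose $\wh g=|k|\wh f$ and use the upper bound for one of the two factors. \qed

\end{document}
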